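# Separators and Sections: A Tight Bound for Embedding the Ulam Metric into ℓ₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ulam distance of two permutations of $n$ keys is the least number of keys that must be moved to turn one into the other. We study how faithfully this metric can be represented in $\ell_1$.

We prove that every embedding has distortion $\Omega(\log n)$. The proof treats each Fourier term of a cut like a node of a block search tree, whose separators divide a word into sections. It sorts the sections into layers by weight, and reduces the problem to an estimate for insertions into three sections. Thus the optimal distortion is $\Theta(\log n)$. This closes the gap between the $O(\log n)$ embedding [Charikar and Krauthgamer; ToC'06] and the $\Omega(\log n/\log\log n)$ lower bound [Andoni and Krauthgamer; FOCS'07].

## 1 Introduction

Comparing two orderings of the same keys is a basic task in sorting, ranking, and sequence analysis. A *move* removes one key from a permutation and reinserts it anywhere. The *Ulam distance* $U(P,Q)$ is the least number of moves that turn $P$ into $Q$, i.e. $n$ minus the length of a longest common subsequence. It is within a factor two of their edit distance.

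A map $\psi$ into $\ell_1$ has *distortion* at most $D$ if, after scaling,
$$U(P,Q)\le\|\psi(P)-\psi(Q)\|_1\le D\cdot U(P,Q)\qquad\text{for all }P,Q.$$
Such a map makes algorithms for $\ell_1$ available for permutations, at a loss of $D$ in the approximation.

**Embeddings and Unique Representation.** Charikar and Krauthgamer [4] gave an embedding with distortion $O(\log n)$. Charikar, Geri, Kim, and Kuszmaul [3] obtained this bound with a randomized map into Hamming space. One can read such a map as a uniquely represented data structure, whose expansion is the number of cells that a move changes. Constant distortion is possible if $\ell_1$ is replaced by an iterated product of norms [1]. A different notion of distortion, for the Ulam *similarity*, is studied in [6].

**Lower Bounds for Strings and Permutations.** For edit distance on arbitrary strings, Fourier analysis gives an $\Omega(\log n)$ lower bound [8, 9]. A recent preprint [11] raises this to $\exp(\Omega(\sqrt{\log n\log\log n}))$, matching [12] up to the constant in the exponent. These constructions use repeated letters.

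For permutations, the best lower bound we know of is $\Omega(\log n/\log\log n)$, by Andoni and Krauthgamer [2]. It rearranges random strings at several scales, which are a polylogarithmic factor apart. There is an obstacle to using all scales. A cut may record the distance $G$ between two keys up to precision $L$, and so notice $\log(G/L)$ scales while depending on only two keys.

| | Reference | Distortion in $\ell_1$ |
|---|---|---|
| Upper bound | Charikar and Krauthgamer [4] | $O(\log n)$ |
| Lower bound | Andoni and Krauthgamer [2] | $\Omega(\log n/\log\log n)$ |
| Lower bound | Theorem 10 | $\Omega(\log n)$ |

*Table 1: Known bounds and the new bound for permutations of $n$ keys.*

### 1.1 Contribution and Paper Outline

We show that the least distortion of the Ulam metric in $\ell_1$ is $\Theta(\log n)$.

Our proof has parallels with the analysis of randomized block search trees by Safavi and Seybold [13]. They describe the $\alpha$ separators of a node by the weights of its $\alpha+1$ sections, and they sum costs over geometrically growing layers. Their write bound rests on confining an update to three sections, however large $\alpha$ is. We use their terminology for the Fourier terms of a cut, where an insertion becomes a translation of the section weights (Section 2).

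Each section then has a weight and a wavelength. Section 3 shows that a term notices only $O(\alpha+1)$ scales, unless some section has a much shorter wavelength than all heavier sections. We call this a *drop*. Section 4 is the main new step, and shows that large drops are rare by varying three sections. Section 5 derives the distortion bound.

Several tools come from elsewhere. Random strings, rearranged runs, and Fourier expansion are used in [2]. Summing the failures of monotonicity of a cut along geodesics is the method of coarse differentiation [5, 10]. Smooth dyadic localization and the Calderón–Zygmund stopping argument are standard in analysis [14]. Unlike [2], we make no claim about sketches or squared Euclidean distances.

## 2 Words, Separators, and Sections

The symbols $L,G,Z,\lambda$ always range over $\{1,2,4,\dots\}$. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$.

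Let $\Sigma$ be a finite alphabet with at least two letters. Fix a function $f:\Sigma^*\to\{0,1\}$ that vanishes on all but finitely many words. Let $w-i$ be the word $w$ without its $i$-th letter. The *influence* of $f$ is
$$I=\sum_{m\ge1}\sum_{i=1}^m\Pr_{w\in\Sigma^m}[f(w)\ne f(w-i)].$$

A word of length $m$ has *slots* $0,\dots,m$, where slot $i$ follows the $i$-th letter. A random *$L$-shuffle* $\sigma$ is defined as follows. Mark each integer independently with probability $1/(8L)$. A slot $i\in[L,m-L]$ is *active* if it is marked and no other integer at distance less than $2L$ is marked. At each active slot, exchange the preceding $L$ letters with the following $L$ letters. These runs are disjoint, so $\sigma$ is an involution on the positions. Put
$$T_L=\sum_{m\ge0}\ \Pr_{w\in\Sigma^m,\,\sigma}[f(w)\ne f(\sigma w)].$$
Our goal is the inequality $\sum_L T_L\lesssim I$.

Choose a real orthonormal basis $\chi_0=1,\chi_1,\dots$ for the functions on $\Sigma$ under the uniform distribution. On $\Sigma^m$, we expand $f$ in the orthonormal *terms* $\prod_{i=1}^\alpha\chi_{c_i}(w_{\pi_i})$, where $\alpha\ge0$, $\pi_1<\dots<\pi_\alpha$, and all $c_i\neq0$.

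The positions $\pi_i$, together with $\pi_0=0$ and $\pi_{\alpha+1}=m+1$, are the *separators* of the term. For $0\le j\le\alpha$, *section* $j$ consists of the slots between $\pi_j$ and $\pi_{j+1}$. Its *weight* is their number $X_j=\pi_{j+1}-\pi_j$.

**Observation 1.** *The terms of all lengths correspond bijectively to the pairs $(c,X)$, where $c=(c_1,\dots,c_\alpha)$ and $X\in\mathbb Z^{\alpha+1}$ is positive. Inserting $t$ non-separator positions into section $j$ replaces $X$ by $X+te_j$.*

Let $f_c(X)$ be the coefficient of the term $(c,X)$, and set $f_c(X)=0$ if $X$ is not positive. The following lemma is proved in Appendix A.

**Lemma 2 (Fan-out).** *We have $V:=\sum_{c,X}(\alpha+1)f_c(X)^2\le2I$.*

**Layers and Profiles.** We assign weights to overlapping layers. Let $\varphi_G(t)=\cos(\frac\pi2\log_2\frac tG)$ for $G/2<t<2G$, and $\varphi_G(t)=0$ otherwise. For $t\ge1$, the vector $\varphi(t)=(\varphi_G(t))_G$ is a non-negative unit vector, and it is Lipschitz in $\log t$.

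For $\mathbf G=(G_0,\dots,G_\alpha)$ put $\Phi_{\mathbf G}(X)=\prod_j\varphi_{G_j}(X_j)$. For positive $X$ and $X'$, the unit vectors $\Phi(X)=(\Phi_{\mathbf G}(X))_{\mathbf G}$ satisfy
$$\|\Phi(X)-\Phi(X')\|^2\le\sum_j\|\varphi(X_j)-\varphi(X'_j)\|^2\lesssim\sum_j\frac{(X_j-X_j')^2}{X_j^2}.\tag{1}$$
The first step is $1-\prod_j\theta_j\le\sum_j(1-\theta_j)$, applied to $\theta_j=\langle\varphi(X_j),\varphi(X_j')\rangle\in[0,1]$.

Let $f_{c,\mathbf G}=f_c\Phi_{\mathbf G}$, a finitely supported function on $\mathbb Z^{\alpha+1}$. A *profile* is a triple $(c,\mathbf G,\omega)$ with $\omega\in(-\pi,\pi]^{\alpha+1}$. Profiles carry the measure
$$d\nu=\Big|\sum_X f_{c,\mathbf G}(X)e^{-i\langle\omega,X\rangle}\Big|^2\frac{d\omega}{(2\pi)^{\alpha+1}}.$$
Plancherel's identity gives $\int(\alpha+1)\,d\nu=V$.

The *wavelength* $\rho_j$ of section $j$ is the least $\rho\in\{1,2,4,\dots\}$ with $\rho|\omega_j|\ge1/2$, or $\infty$ if $\omega_j=0$. A finite wavelength satisfies $\rho_j|\omega_j|\in[1/2,\pi]$. We also add two *outer* sections $j=-1$ and $j=\alpha+1$, with $X_j=G_j=\rho_j=\infty$, $\omega_j=0$, and $e_j=0$. Sums over sections exclude these two.

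### 2.1 Repeated Insertions at One Place

Let $\zeta^{(k)}$ be the first $k$ letters of a uniformly random sequence $\zeta$. For words $x,x'$, the *line* of length $Z$ is the random sequence
$$g(k)=f(x\,\zeta^{(k)}x'),\qquad 0\le k<Z.$$
The *mirrored line* uses the reversal of $\zeta^{(k)}$ instead.

A *step* is a Boolean sequence that changes its value at most once. Let $g^\circ$ be a step nearest to $g$ in Hamming distance, with ties broken by a fixed rule. Let $J(Z)$ be the expected distance from $g$ to $g^\circ$, summed over both kinds of line and over all $x,x'$ with weight $|\Sigma|^{-|x|-|x'|}$. Appendix A proves that lines are nearly steps at most scales.

**Lemma 3 (Steps).** *We have $\sum_Z J(Z)/Z^2\le2I$.*

## 3 Bounds for Shuffles and the Layers of a Profile

A profile *notices* the scale $L$ if some section has $\rho_j\le L\le G_j$. Let $\Lambda$ be the number of scales that it notices.

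**Lemma 4 (Shuffle).** *We have $\sum_LT_L\lesssim V+\int\Lambda\,d\nu$.*

A shuffle rarely breaks a light section, and it changes the weights of the heavy sections by $O(L)$. The proof makes this precise.

*Proof.* Put
$$\beta_L(X)=\sum_j\min\{X_j/L,\;L/X_j\},\qquad S_L=\sum_{c,X}f_c(X)^2\beta_L(X).$$
Summing geometric series gives $\sum_LS_L\lesssim V$.

Fix $L$. A shuffle $\sigma$ permutes the terms of each length. By Parseval's identity, $T_L$ is the sum over all terms of $\mathbb E(b-b')^2$, where $b$ is the coefficient of the term and $b'$ is that of its image.

Call a section *long* if its weight exceeds $8L$, and *short* otherwise. It is *torn* if its two separators have different displacements under $\sigma$, where $\pi_0$ and $\pi_{\alpha+1}$ have displacement zero. A torn section contains an end slot or the middle slot of an exchange. So section $j$ is torn with probability at most $3X_j/(8L)$. We split the pairs of a term and a shuffle into three cases.

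*Case 1: a short section is torn.* In the image, its two separators are at distance at most $10L$, and again have different displacements. Hence the image has a torn section of weight at most $10L$. We use $(b-b')^2\le2b^2+2b'^2$ and sum the second part over images. This case contributes $O(S_L)$.

For the other cases, group the separators that are joined by short sections. Give displacement zero to the groups of $\pi_0$ and $\pi_{\alpha+1}$. Give every other group the displacement of its first separator.

These first separators are more than $8L$ from each other and from both ends. The displacement of a position depends only on the marks within distance $3L$. So their displacements are independent and have one fixed symmetric distribution on $\{0,\pm L\}$.

Let $\xi$ be the resulting change of the section weights. It vanishes on short sections, has $|\xi_j|\le2L$, and its distribution depends only on $L$ and the set of long sections. Outside Case 1, the image of $(c,X)$ is $(c,X')$ with $X'=X+\xi$.

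*Case 2: no short section is torn, and some $X_j\in(4L,32L]$.* Then $X_j'\in(4L,34L]$, so both $\beta_L(X)$ and $\beta_L(X')$ are at least $1/34$. This case also contributes $O(S_L)$.

*Case 3: all other pairs.* Expanding the squares gives
$$(b-b')^2\le\|b\,\Phi(X)-b'\Phi(X')\|^2+\tfrac12(b^2+b'^2)\|\Phi(X)-\Phi(X')\|^2.$$
By (1), the last squared norm is $O(\min\{\beta_L(X),\beta_L(X')\})$. So the second summand contributes $O(S_L)$.

The first summand is $\sum_{\mathbf G}(f_{c,\mathbf G}(X)-f_{c,\mathbf G}(X+\xi))^2$. As no $X_j$ lies in $(4L,32L]$, a vector $\mathbf G$ contributes only if $\{j:G_j>8L\}$ is the set of long sections. Thus $\mathbf G$ determines the distribution of $\xi$. We drop the case condition, extend the sum to all $X\in\mathbb Z^{\alpha+1}$, and apply Plancherel's identity:
$$T_L\le O(S_L)+\int\mathbb E\big|1-e^{i\langle\omega,\xi\rangle}\big|^2d\nu\le O(S_L)+4\int\min\Big\{1,\sum_{j:\,G_j>8L}L^2\omega_j^2\Big\}\,d\nu.$$
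For the last step, note that $\langle\omega,\xi\rangle$ is a sum of independent centered displacements, each multiplied by the difference of the frequencies of two consecutive long sections.

If a profile does not notice $L$, every $j$ in the last sum has $L|\omega_j|<1/2$. For fixed $j$, the sum of $L^2\omega_j^2$ over such $L$ is less than one. Summing over $L$ proves the lemma. ∎

Next we isolate the profiles for which $\Lambda$ is much larger than $\alpha$. For $\lambda\ge16$ and $G\ge\lambda^{15}$, set
$$\delta=\lambda^{-4},\qquad K=\lambda^{12}=\delta^{-3},\qquad Z=G/\lambda^3,\qquad W=3\lambda G.\tag2$$
A profile has a *$(G,\lambda)$-drop* if there are sections $j'<j<j''$ and a scale $L\le Z/K$ with
$$G_j=G,\qquad G_{j'},G_{j''}\ge2G,\qquad\sum_{j'<i<j''}G_i\le\lambda G,\tag3$$
$$L|\omega_j|\in[1/2,\pi],\qquad KL|\omega_{j'}|\le1,\qquad KL|\omega_{j''}|\le1.\tag4$$
The sections $j'$ and $j''$ may be outer. Let $\nu(G,\lambda)$ be the measure of these profiles.

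**Lemma 5 (Layers).** *We have $\int\Lambda\,d\nu\lesssim V+\sum_{\lambda\ge16}\log\lambda\sum_{G\ge\lambda^{15}}\nu(G,\lambda)$.*

*Proof.* Fix a profile and let $r(G)=\min\{\rho_j:G_j\ge G\}$. This function is non-decreasing and eventually infinite. Assign each noticed scale $L$ to the largest $G$ with $r(G)\le L$. Then $L\le G$ and $r(G)\le L<r(2G)$.

Consider a layer $G$ that receives a scale. Some section $j$ has $G_j=G$ and $\rho_j=r(G)$, so there are at most $\alpha+1$ such layers. The layer receives at most $1+\log_2\kappa$ scales, where
$$\kappa=\min\{G,r(2G)\}/\rho_j.$$
Thus the layers with $\kappa<16^{15}$ receive $O(\alpha+1)$ scales in total.

For any other layer, let $\lambda$ be maximal with $\lambda^{15}\le\kappa$. The layer receives $O(\log\lambda)$ scales. If $\sum_{i:G_i\le G}G_i/G>\lambda$, we charge them to this sum. Over all $G$, these sums total at most $2(\alpha+1)$.

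Otherwise let $j'$ and $j''$ be the nearest sections on the two sides of $j$ whose layers are at least $2G$. Then (3) holds. For $L=\rho_j$ we have $\lambda^{15}L\le\min\{G,\rho_{j'},\rho_{j''}\}$, which gives $L\le Z/K$ and (4). So the profile has a $(G,\lambda)$-drop. Integrating over the profiles finishes the proof. ∎

## 4 Bounds on Drops using Three Sections

Fix $G,\lambda$ and the parameters (2). To detect drops, we insert random letters at three places of a word.

### 4.1 Frames

We add two end markers $\vdash$ and $\dashv$. Extend $f$ by $f(x{\vdash}w{\dashv}x')=f(w)$ for $x,w,x'\in\Sigma^*$. In this subsection, a word that lacks either marker is given the value zero.

A *frame* is a quadruple of words $(p,u,v,q)$ with $1\le|u|,|v|\le W$ that satisfies both conditions below.

- Either $p$ begins with $\vdash$, or $p$ is empty and $u$ contains one $\vdash$.
- Either $q$ ends with $\dashv$, or $q$ is empty and $v$ contains one $\dashv$.

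All other letters are from $\Sigma$. The *shape* of a frame consists of the four lengths and the two marker positions. The symbol $\sum_{\rm frames}$ denotes the sum over shapes of the average over the letters. A marker counts as a separator of every term.

Fix a frame. Let $y,z,y'$ be independent uniform sequences, and let $\tilde u\in\Sigma^{|u|}$ and $\tilde v\in\Sigma^{|v|}$ be independent and uniform. For integer points $t\in[0,4Z)^3$ put
$$f_{11}(t)=f\big(p\;y^{(t_1)}\,u\;z^{(t_2)}\,v\;y'^{(t_3)}\,q\big).$$
Define $f_{01}$ by replacing $u$ with $\tilde u$, define $f_{10}$ by replacing $v$ with $\tilde v$, and define $f_{00}$ by replacing both. Let
$$h=f_{11}-f_{01}-f_{10}+f_{00},\qquad H=\mathbb E\,h.$$

We use seven families of lines of length $4Z$, with one line of each family through every $t$. The first four are $t_2\mapsto f_{ab}(t)$. The other three are
$$\begin{aligned}
t_1&\mapsto f\big(p\;\zeta^{(t_1+|u|+t_2)}\,v\;y'^{(t_3)}q\big),\\
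t_1&\mapsto f\big(p\;\zeta^{(t_1+|u|+t_2)}\,\tilde v\;y'^{(t_3)}q\big),\\
t_3&\mapsto f\big(p\;y^{(t_1)}u\;z^{(t_2)}\operatorname{reverse}(\zeta^{(|v|+t_3)})\,q\big).
\end{aligned}\tag5$$
Let $\operatorname{err}(t)$ be the expected number of these seven lines that differ at $t$ from their nearest step.

For a box $R$ of dimensions $KL\times2L\times KL$, let $\langle H\rangle_R$ be the signed average of $H$ over $R$. The sign is $+$ on the lower half of the second coordinate and $-$ on the upper half. For each $L\le Z/K$, tile the cube $[Z,2Z)^3$ with such boxes. The *energy* of $H$ is the sum over all these tiles,
$$\mathcal E(H)=\sum_R|R|\,\langle H\rangle_R^2.$$

**Lemma 6 (Three Sections).** *Every frame has $\mathcal E(H)\lesssim\delta\sum_t\mathbb E|h(t)|+\sum_t\operatorname{err}(t)$.*

Orthogonality alone gives this bound without the factor $\delta$. The gain arises because, where $h$ is small, the changes of the steps cannot concentrate in a thin box.

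*Proof.* Replace each line $t_2\mapsto f_{ab}(t)$ by its nearest step, giving $f_{ab}^\circ$, and form $h^\circ$ from these four functions. Let $M(t)=\mathbb E|h(t)|+\operatorname{err}(t)$. Then
$$|h^\circ|\le2,\qquad \mathbb E|h-h^\circ|\le\min\{4,\operatorname{err}\},\qquad\mathbb E|h^\circ|\le M.$$
The signed indicators of the tiles are pairwise orthogonal. By Bessel's inequality, $\mathcal E(H)\le2\mathcal E(\mathbb Eh^\circ)+8\sum_t\operatorname{err}(t)$. It remains to show $\mathcal E(\mathbb Eh^\circ)\lesssim\delta\sum_tM(t)$.

For a tile $R=Q_1\times A\times Q_3$, pick $(t_1,t_3)\in Q_1\times Q_3$ uniformly. Let the random variable $a_R$ be the signed average of $h^\circ$ over $t_2\in A$. Then $\langle\mathbb Eh^\circ\rangle_R=\mathbb Ea_R$. Moreover $|a_R|\le 2$, and $a_R=0$ unless one of the four steps changes its value within $A$.

The tile lies in one dyadic cube $Q\subseteq[Z,2Z)^3$ of side $s=KL$. Let $3Q$ be the concentric cube of side $3s$. Call $Q$ *heavy* if $\sum_{t\in3Q}M(t)>\delta^2|Q|$, and *light* otherwise.

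*Heavy cubes.* The maximal heavy cubes are disjoint. By the Vitali covering lemma, applied to their triples, their total size is $O(\delta^{-2}\sum_tM(t))$.

Consider a maximal heavy cube of side $s_*$. For each $L$, every line in the second direction meets at most four tiles in which one of its steps changes. So the tiles inside this cube contribute at most
$$\sum_{L\le s_*/K}s_*^2\cdot4\cdot2L\cdot2^2\lesssim s_*^3/K.$$
As $K=\delta^{-3}$, the tiles of all heavy cubes contribute $O(\delta\sum_tM(t))$.

*Light cubes.* We claim that $\Pr[a_R\ne0]\lesssim\delta$ if $Q$ is light. Put $d=\delta s$, an even integer that is at least $4L$. Let
$$Y_{ab}(t)=\Pr[f_{ab}(t)\ne f_{ab}(t+(0,d,0))],$$
$$R^-=Q_1\times(\min A-d/2,\ \min A]\times Q_3.$$
The box $R^-$ and its translates by $d$ along each axis lie in $3Q$. Each has size $\delta|Q|/2$, so $M$ has average at most $2\delta$ on each of them.

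A step that changes within $A$ takes different values at $t_2$ and $t_2+d$, for all $t_2$ in the range of $R^-$. Hence
$$\Pr[a_R\ne0]\le\sum_{a,b}\ \operatorname*{avg}_{t\in R^-}Y_{ab}(t)+O(\delta).$$

In $f_{01}$, the word $y^{(t_1)}\tilde u\,z^{(t_2)}$ is uniform, and raising $t_2$ by $d$ appends $d$ uniform letters to it. Therefore $Y_{01}(t)=\Pr[g(t_1)\ne g(t_1+d)]$, where $g$ is the first line in (5). The step $g^\circ$ has $g^\circ(t_1)\ne g^\circ(t_1+d)$ for at most $d$ of the $s$ values $t_1\in Q_1$. Passing from $g^\circ$ to $g$ adds at most $\operatorname{err}(t)+\operatorname{err}(t+(d,0,0))$. So $Y_{01}$ has average $O(\delta)$ on $R^-$.

The second line in (5) gives the same bound for $Y_{00}$. For $Y_{10}$, the $d$ new letters are prepended to the uniform word $\tilde v\,y'^{(t_3)}$. So the third line gives the bound by averaging over $t_3$. Finally, the definition of $h$ implies
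$$Y_{11}(t)\le Y_{01}(t)+Y_{10}(t)+Y_{00}(t)+\mathbb E|h(t)|+\mathbb E|h(t+(0,d,0))|.$$
This also has average $O(\delta)$, which proves the claim.

By Cauchy–Schwarz, $(\mathbb Ea_R)^2\lesssim\delta\,\mathbb Ea_R^2$ for the tiles of light cubes. Bessel's inequality on each line in the second direction gives
$$\sum_R|R|\,\mathbb Ea_R^2\le\sum_t\mathbb E\,h^\circ(t)^2\le2\sum_tM(t).$$
So these tiles contribute $O(\delta\sum_tM(t))$ as well. ∎

**Lemma 7.** *We have*
$$\sum_{\rm frames}\mathcal E(H)\lesssim\delta W^2Z^3\sum_{c,X}f_c(X)^2\sum_{j:\,X_j\le3W}X_j\;+\;W^2Z^2J(4Z).$$

*Proof.* We sum the two parts of Lemma 6. Since $h$ is integer valued, $|h|\le h^2$. Fix a shape and a point $t$, and average over all letters. By Parseval's identity, the mean of $h(t)^2$ is at most four times the sum of the squared coefficients of the terms with a separator in both $u$ and $v$.

Now fix a term $(c,X)$ and one of the $O(W^2Z^3)$ choices of $|u|,|v|,t$. The shape is determined by the position of the slot that follows $u$. If both $u$ and $v$ contain separators, this slot lies in a section of weight at most $2W+4Z\le3W$. There are $\sum_{j:X_j\le3W}X_j$ such slots, which gives the first summand.

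For the second, fix a family of lines, the lengths $|u|,|v|$, and the two coordinates of $t$ that are constant along a line. There are $O(W^2Z^2)$ choices. A line whose words lack a marker is identically zero. Every other line is a line or mirrored line from Section 2.1, where $x$ and $x'$ lie between the markers and the growing part. For each shape, $x$ and $x'$ are independent uniform words. Different shapes give different pairs $(|x|,|x'|)$. So each choice contributes at most $J(4Z)$. ∎

### 4.2 From Frames to Drops

It remains to show that every drop contributes to the energy of many frames.

**Theorem 8 (Drops).** *For every $\lambda\ge16$, we have $\sum_{G\ge\lambda^{15}}\nu(G,\lambda)\lesssim I/\lambda$.*

*Proof.* For a triple $\tau=(j',j,j'')$ of sections with $j'<j<j''$, write $t^\tau=t_1e_{j'}+t_2e_j+t_3e_{j''}$. For a function $g$ on $\mathbb Z^{\alpha+1}$, define
$$B_{\tau,L}\,g(X)=\big\langle t\mapsto g(X+t^\tau)\big\rangle_{[0,KL)\times[0,2L)\times[0,KL)}.$$
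This is a convolution. Its Fourier multiplier has modulus
$$|D_{KL}(\omega_{j'})\,D_{KL}(\omega_{j''})\,D_L(\omega_j)\sin(L\omega_j/2)|,\qquad D_k(\omega)=\frac1k\sum_{l=0}^{k-1}e^{il\omega}.$$
We have $|D_k(\omega)|\ge2/\pi$ for $k|\omega|\le\pi$. So the modulus is bounded below by a constant under (4), and
$$\nu(G,\lambda)\lesssim\sum_{c,\mathbf G}\ \sum_{\tau\text{ with (3)}}\ \sum_{L\le Z/K}\ \sum_X\big(B_{\tau,L}f_{c,\mathbf G}(X)\big)^2.\tag6$$

*Removing the layers.* Call $X$ *feasible* for $\tau$ if it is positive and
$$X_{j'},X_j,X_{j''}\ge G/4,\qquad X_j\le2G,\qquad\sum_{j'<i<j''}X_i\le2\lambda G.$$
The operator shifts coordinates by less than $Z\le G/4$, so only feasible $X$ contribute to (6). For feasible $X$, we replace $\Phi(X+t^\tau)$ by $\Phi(X)$ and use (1):
$$\sum_{\mathbf G}\big(B_{\tau,L}f_{c,\mathbf G}(X)\big)^2\lesssim\big(B_{\tau,L}f_c(X)\big)^2+\Big(\frac{KL}G\Big)^2\operatorname*{avg}_t f_c(X+t^\tau)^2.$$

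To sum the last part, fix $t$ and $X'=X+t^\tau$. The middle section of $\tau$ must have $X_j'\in[G/4,3G]$, which holds for $O(1)$ values of $G$. Given $j$, feasibility leaves $O(\lambda)$ choices for each of $j'$ and $j''$. Also $\sum_{L\le Z/K}(KL/G)^2\lesssim\lambda^{-6}$. Consequently
$$\sum_G\nu(G,\lambda)\lesssim\lambda^{-4}V+\sum_GF(G),\tag7$$
where
$$F(G)=\sum_{c,\tau}\ \sum_{X\text{ feasible}}\ \sum_{L\le Z/K}\big(B_{\tau,L}f_c(X)\big)^2.$$

*Counting frames.* Fix a shape, and expand $H(t)$ as a function of the letters of the frame. The expectation removes all terms with a separator among the inserted letters. The alternating sum removes all terms without a separator in $u$, and all terms without one in $v$.

For a remaining term, the three places of insertion lie in distinct sections, which form a triple $\tau$. Here $j'=-1$ if $u$ contains $\vdash$, and $j''=\alpha+1$ if $v$ contains $\dashv$. By Observation 1, the coefficient is $f_c(X^0+t^\tau)$, where $X^0$ is the weight vector at $t=0$. By Parseval's identity, this term and a tile $R$ of scale $L$ with lowest corner $t_R$ contribute
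$$|R|\,\big(B_{\tau,L}f_c(X^0+t_R^\tau)\big)^2$$
to $\sum_{\rm frames}\mathcal E(H)$.

Conversely, fix $c$, $\tau$, a feasible $X$, and a tile $R$ of scale $L$. Put $X^0=X-t_R^\tau$. The three sections of $\tau$ have weight at least $G/4-2Z\ge G/8$ in $X^0$. Choose one of the last $G/8$ slots of section $j'$, and one of the first $G/8$ slots in each of the sections $j$ and $j''$. For an outer section, this means placing between $0$ and $G/8-1$ letters beyond the marker.

Cutting at these slots gives a shape with $|u|,|v|\le2\lambda G+G/8\le W$, together with a remaining term. The shape, the term, and the tile determine all the choices made. The tiles of one scale have total size $Z^3$, so
$$\sum_{\rm frames}\mathcal E(H)\ge(G/8)^3Z^3F(G).$$

*Summing the layers.* With Lemma 7 and (2), this yields
$$F(G)\lesssim\delta\lambda^2\sum_{c,X}f_c(X)^2\sum_{j:\,X_j\le9\lambda G}\frac{X_j}G\;+\;\frac1\lambda\cdot\frac{J(4Z)}{Z^2}.$$
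For each section, the sum of $X_j/G$ over $G\ge X_j/(9\lambda)$ is at most $18\lambda$. Distinct $G$ give distinct $Z$. By Lemmas 2 and 3,
$$\sum_GF(G)\lesssim\delta\lambda^3V+I/\lambda\lesssim I/\lambda.$$
Together with (7), this proves the theorem. ∎

## 5 Bounds for the Distortion based on Cuts

The preceding bounds combine to the inequality announced in Section 2.

**Theorem 9.** *Every finitely supported $f:\Sigma^*\to\{0,1\}$ satisfies $\sum_LT_L\lesssim I$, with a constant independent of $\Sigma$.*

*Proof.* Lemmas 2, 4, and 5 and Theorem 8 give $\sum_LT_L\lesssim I+I\sum_{\lambda\ge16}(\log\lambda)/\lambda$. The series converges, since $\lambda$ ranges over powers of two. ∎

We use two published results. First, the metric of a finite subset of $\ell_1$ is a non-negative combination of cut metrics $|f(\cdot)-f(\cdot)|$ with Boolean $f$, and conversely [7]. Second, the Ulam metric on $n$ keys embeds into $\ell_1$ with distortion $O(\log n)$ [4].

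**Theorem 10 (Distortion).** *The least distortion of an embedding of the Ulam metric on $n$ keys into $\ell_1$ is $\Theta(\log n)$.*

*Proof.* Only the lower bound remains. Let $\psi$ have distortion $D$, scaled as in Section 1. Let $\Sigma=\{1,\dots,n\}$ and $N=\lfloor\sqrt n\rfloor$.

For a word $w$, let the permutation $P_w$ list the letters of $w$ in order of first occurrence, followed by the missing keys in increasing order. Deleting one letter of $w$ changes $P_w$ by at most one move. Define
$$\Psi(w)=\begin{cases}\psi(P_w)&\text{if }|w|\le N,\\ \psi(P_\emptyset)&\text{otherwise,}\end{cases}$$
where $\emptyset$ is the empty word. The range of $\Psi$ is finite, so
$$\|\Psi(w)-\Psi(w')\|_1=\sum_fa_f\,|f(w)-f(w')|,\qquad a_f\ge0,$$
where each $f(w)$ is a Boolean function of $\Psi(w)$. After complementing, we may assume $f(\emptyset)=0$. Then each $f$ vanishes on words longer than $N$, and Theorem 9 applies to it.

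A deletion changes $\Psi(w)$ by at most $D$ if $|w|\le N$, by at most $DN$ if $|w|=N+1$, and not at all otherwise. Hence
$$\sum_fa_fI(f)\le\sum_{m\le N}mD+(N+1)DN\lesssim DN^2.$$

Next let $L\le N/8$ and $N/2\le m\le N$. A uniform word $w\in\Sigma^m$ has distinct letters with probability at least $1-m^2/(2n)\ge1/2$. In that case, no common subsequence of $P_w$ and $P_{\sigma w}$ uses both runs of an exchange. So $U(P_w,P_{\sigma w})$ is at least $L$ times the number of active slots. The expected number of active slots is at least $(m-2L)/(16L)\ge m/(32L)$. Therefore
$$\sum_fa_fT_L(f)\ge\sum_{N/2\le m\le N}\frac m{64}=\Omega(N^2).$$

There are $\Omega(\log n)$ scales $L\le N/8$. Theorem 9 now gives $N^2\log n\lesssim DN^2$. ∎

The theorem also limits the write-efficiency of uniquely represented lists whose memory reflects their distance.

**Corollary 11 (Writes).** *Suppose that a data structure stores each permutation of $n$ keys in a memory state determined by the permutation and a random seed. Suppose also that the states of any $P$ and $Q$ differ in at least $U(P,Q)$ cells in expectation. Then some single move changes $\Omega(\log n)$ cells in expectation.*

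*Proof.* If every move changes at most $D$ cells in expectation, the expected number of differing cells lies between $U$ and $D\cdot U$. It is a non-negative combination of cut metrics, so Theorem 10 applies. ∎

## A Additional Proofs

*Proof of Lemma 2.* Let $w^i$ be $w$ with its $i$-th letter resampled. Parseval's identity and $w-i=w^i-i$ give
$$\sum_{c,X}\alpha f_c(X)^2=\frac12\sum_m\sum_{i=1}^m\Pr_{w\in\Sigma^m}[f(w)\ne f(w^i)]\le I.$$

Let $\gamma_m$ be the probability that deleting a uniform position from a uniform word of length $m$ changes $f$. The means of $f$ on $\Sigma^m$ and $\Sigma^{m-1}$ differ by at most $\gamma_m$, and the means are eventually zero. Hence
$$\sum_{c,X}f_c(X)^2=\sum_{m\ge0}\mathbb E_{w\in\Sigma^m}f(w)\le\sum_{m\ge0}\sum_{k>m}\gamma_k=\sum_kk\gamma_k=I.$$
Adding the two bounds proves the lemma. ∎

*Proof of Lemma 3.* Reversing all words preserves $I$, so it suffices to bound the share of the unmirrored lines by $I$. We use the formula for $g(k)$ for all $k\ge0$. With $\mu(x)=|\Sigma|^{-|x|}$, put
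$$I_L=\sum_{x,x'}\mu(x)\mu(x')\Pr[g(0)\ne g(L)],$$
$$\Delta_L=\sum_{x,x'}\mu(x)\mu(x')\Pr[g(0)=g(2L)\ne g(L)].$$
Both sums are finite, and $I_1=I$. Shifting all arguments of $g$ by $k\ge0$ cannot increase them, since this only restricts the sums to $|x|\ge k$. For Boolean values,
$$2\cdot\mathbf 1[g(0)=g(2L)\ne g(L)]=|g(0)-g(L)|+|g(L)-g(2L)|-|g(0)-g(2L)|.$$
Thus $2\Delta_L\le2I_L-I_{2L}$, and telescoping gives $\sum_L\Delta_L/L\le I$.

Call a dyadic interval $[k,k+2L]\subseteq[0,Z]$ *defective* if $g(k)=g(k+2L)\ne g(k+L)$. On each maximal defective interval, overwrite $g$ with its value at the endpoints. Dyadic intervals inside an overwritten one are now constant. Every other dyadic interval was not defective, and keeps its values at its endpoints and midpoint.

So no defective interval remains. By the identity above, the total variation of the new sequence equals $|g(0)-g(Z)|\le1$, i.e. it is a step. There are $Z/(2L)$ dyadic intervals of length $2L$, and overwriting one changes fewer than $2L$ values. The unmirrored share of $J(Z)$ is therefore at most $Z\sum_{L<Z}\Delta_L$. Finally,
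$$\sum_Z\frac1Z\sum_{L<Z}\Delta_L=\sum_L\frac{\Delta_L}L\le I.\qquad∎$$
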